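\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}

\title[Hamilton Powers of Strongly Connected Digraphs]{Hamilton Powers of Strongly Connected Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every strongly connected digraph, we determine the least Hamiltonian power up to an additive error of five: a Hall-type condition that is necessary for the $k^{th}$ power to be Hamiltonian is sufficient for the $(k+5)^{th}$. It follows that this exponent can be computed to within five in polynomial time, and that its maximum over connected $n$-vertex regular digraphs is $n^{1/3}+O(1)$.
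\end{abstract}

\maketitle

\section{Preliminaries}

Let $G=(V,A)$ be a strongly connected digraph on $n\ge 2$ vertices, and let $d(u,v)$ be the length of a shortest directed path (dipath) from $u$ to $v$. The power $G^k$ has an arc $uv$ whenever $1\le d(u,v)\le k$, and the \emph{Hamiltonicity exponent} $h(G)$ is the least $k$ for which $G^k$ is Hamiltonian. For undirected graphs the exponent is at most three, by a theorem of Sekanina and Karaganis \cite{karaganis,sekanina}, and at most two in the two-connected case, by Fleischner's theorem \cite{fleischner}. For digraphs it can grow linearly with $n$, and it has mostly been studied one class at a time. Schaar and Wojda \cite{schaarwojda} proved that $h(G)\le\lceil n/(2c)\rceil$ for $c$-strongly connected digraphs. Col\'on and Urschel \cite{colonurschel} proved that $h(G)\le\lceil\frac12\sqrt n\log_2^2n\rceil$ for Eulerian digraphs, and found Eulerian examples with $h(G)>\lfloor\sqrt n/2\rfloor$.

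The estimates that apply to an arbitrary digraph come from the bottleneck asymmetric traveling salesman problem. Let $h^*(G)\le h(G)$ be the least $k$ for which the Held--Karp linear program of $G^k$ is feasible. The results of An, Kleinberg, and Shmoys \cite{aks} give $h(G)=O(\log n/\log\log n)\cdot h^*(G)$. Their argument is a reduction to thin spanning trees, so the recently announced proof of the strong thin tree conjecture \cite{thin} improves the factor to a constant. We show that the loss need only be additive, and that a single kind of obstruction accounts for the exponent of every digraph.

For a nonempty set $Z\subseteq V$, let $B_k(Z)$ be the set of vertices from which $Z$ can be reached in at most $k$ steps, including the vertices of $Z$. Let $s(Z)$ be the number of \emph{source components} of $G-Z$, that is, strong components entered by no arc of $G-Z$. A Hamilton cycle of $G^k$ must enter every vertex of $Z$ and every source component, and it can do so only from $B_k(Z)$. So if $G^k$ is Hamiltonian, then
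\begin{equation}\label{eq:hall}
|B_k(Z)|\ge |Z|+s(Z)\qquad\text{for every nonempty }Z\subseteq V.
\end{equation}
Let $\beta(G)$ be the least positive integer $k$ satisfying \eqref{eq:hall}.

\begin{theorem}\label{thm:main}
Every strongly connected digraph $G$ satisfies
$$\beta(G)\le h^*(G)\le h(G)\le\beta(G)+5.$$
\end{theorem}

Since $h^*(G)$ can be computed in polynomial time (see \cite{aks}), $h(G)$ can be computed to within five in polynomial time. Some error is unavoidable unless $\mathrm P=\mathrm{NP}$, as deciding whether $h(G)=1$ is NP-complete. Theorem \ref{thm:main} also reduces extremal questions about $h$ to counting. As an illustration, we bound the exponent by $\sqrt{n/2}+7$ for Eulerian digraphs and by $n^{1/3}+7$ for regular digraphs (Corollary \ref{cor:euler}); both bounds are tight up to the additive constant (Example \ref{ex:layers}).

The proof has two parts. A topological argument turns \eqref{eq:hall} into a spanning arborescence whose degrees can be balanced by dipaths of length at most $k$, one starting at each vertex (Theorem \ref{thm:tree}). A matroid argument then turns this structure into a Hamilton cycle (Theorem \ref{thm:merge}). We leave two questions open. The best constant in place of five is at least two (Example \ref{ex:claw}), but we do not determine it. Also, the topological argument gives no polynomial-time algorithm for finding the cycle itself.

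\subsection{Notation, Definitions, and Basic Results}

Throughout, $G$ is finite and strongly connected, and has no loops or parallel arcs; opposite arcs are allowed. An arc $uv$ has \emph{tail} $u$ and \emph{head} $v$, and it \emph{enters} a set $S$ if $u\notin S$ and $v\in S$. A digraph is \emph{balanced} if the indegree and outdegree agree at every vertex, and \emph{regular} if all indegrees and outdegrees have the same value. A weakly connected balanced digraph has an Euler circuit, and is called \emph{Eulerian}. An \emph{arborescence} is a tree directed away from a root $r$. We describe it by its parent map $p$, with the convention $p(r)=r$. A \emph{leaf} is a vertex with no children.

The Held--Karp program of a digraph asks for nonnegative arc weights such that the weight entering and the weight leaving each vertex equal one, and the weight entering each nonempty proper vertex set is at least one. Every Hamilton cycle is a solution, so $h^*(G)\le h(G)$.

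\begin{proposition}\label{prop:lower}
We have $\beta(G)\le h^*(G)$.
\end{proposition}

\begin{proof}
Take a Held--Karp solution for $G^k$ and a nonempty set $Z\subseteq V$. Consider the arcs of $G^k$ that have their head in $Z$ or enter a source component of $G-Z$. Their total weight is at least $|Z|+s(Z)$. A dipath of $G$ can enter a source component only from $Z$, so all these arcs have their tails in $B_k(Z)$. Their total weight is therefore at most $|B_k(Z)|$.
\end{proof}

Call a nonempty set $S\subseteq V$ \emph{strong} if $G[S]$ is strongly connected. A family $\cN$ of strong sets is \emph{nested} if any two members are disjoint or comparable by inclusion, and no union of two or more pairwise disjoint members is strong. Subfamilies of nested families are nested. The \emph{core} of $S\in\cN$ consists of the vertices of $S$ that lie in no smaller member of $\cN$. Distinct members have disjoint cores. Every core is nonempty, for otherwise $S$ would be a disjoint union of two or more smaller members.

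These are the nested sets of a building set, in the sense of \cite{feichtnersturmfels,postnikov}; for the building set of a digraph, see \cite{dao}. The next proposition is standard in that theory, and we include its short proof. Let $\one_S$ be the indicator vector of $S$, and let $\Sigma$ be the simplex of nonnegative vectors in $\mathbb R^V$ whose coordinates sum to one.

\begin{proposition}\label{prop:triangulation}
The sets $\sigma(\cN)=\operatorname{conv}\{\one_S/|S|:S\in\cN\}$, for nonempty nested families $\cN$, are simplices of dimension $|\cN|-1$ that triangulate $\Sigma$.
\end{proposition}

\begin{proof}
It is enough to show that each nonnegative $y\in\mathbb R^V$ has exactly one expression $y=\sum_{S\in\cN}\lambda_S\one_S$ with $\cN$ nested and all $\lambda_S>0$. We use induction on the size of the support of $y$, the case $y=0$ being trivial. Let $C_1,\dots,C_j$ be the strong components of the subgraph induced by the support, let $\mu_i$ be the minimum of $y$ on $C_i$, and put $y'=y-\sum_i\mu_i\one_{C_i}$. Then $y'$ is nonnegative and vanishes somewhere in each $C_i$.

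In any expression of $y$, each $C_i$ is a disjoint union of maximal members of $\cN$, and hence is itself a maximal member. Its coefficient is $\mu_i$, because its core is nonempty. The remaining terms form the unique expression of $y'$, which proves uniqueness. Conversely, each set in the expression of $y'$ is a proper subset of some $C_i$. Adding $C_1,\dots,C_j$ to these sets gives a nested family, since a strong union of two or more disjoint members lies inside one $C_i$ and so uses none of the added sets. This proves existence.
\end{proof}

Fix a vertex $r$. For a nested family $\cN$, let $A(\cN)$ consist of the arcs of $G$ that enter some member of $\cN$, together with an artificial loop $rr$ if $V\in\cN$. Let $Z(\cN)$ be the set of tails of $A(\cN)$. It is nonempty whenever $\cN$ is. The following count connects nested families with \eqref{eq:hall}.

\begin{proposition}\label{prop:count}
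If $\cN$ is a nonempty nested family and $Z=Z(\cN)$, then $|\cN|\le|Z|+s(Z)$.
\end{proposition}

\begin{proof}
As the cores are disjoint, it suffices to show that a member $S$ whose core misses $Z$ is a source component of $G-Z$. Suppose that $S$ contains a smaller member. Since $S$ is strong, some arc goes from the core of $S$ to the rest of $S$. This arc enters a smaller member, so its tail is in $Z$, a contradiction. Thus $S$ equals its core and misses $Z$. It is strong, and every arc entering it has its tail in $Z$, so it is a source component of $G-Z$.
\end{proof}

\section{A Proof of Theorem \ref{thm:main} and Extremal Bounds}

By Proposition \ref{prop:lower}, only the inequality $h(G)\le\beta(G)+5$ remains. It follows from the next two theorems, applied with $k=\beta(G)$.

\begin{theorem}\label{thm:tree}
Suppose that $k$ satisfies \eqref{eq:hall}, and let $r\in V$. Then there are a spanning arborescence $T$ of $G$, with root $r$ and parent map $p$, and a map $q:V\to V$ such that
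\begin{equation}\label{eq:q}
d(v,q(v))\le k\quad\text{and}\quad|q^{-1}(v)|=|p^{-1}(v)|\qquad\text{for all }v\in V.
\end{equation}
\end{theorem}

The proof uses the method of the topological Hall theorems of Aharoni and Haxell \cite{aharonihaxell} and of Kalai and Meshulam \cite{kalaimeshulam}. We need two standard facts. First, the join of $j$ nonempty finite sets is $(j-2)$-connected \cite[Section 4.4]{matousek}: every continuous map into it from a sphere of dimension at most $j-2$ extends over the ball. Second, a continuous map of a simplex to itself that sends every face into itself is surjective; this is a form of Brouwer's fixed point theorem.

\begin{proof}
Define a simplicial complex $K$ as follows. Its vertices are the pairs $(u,wv)$ with $u\in V$, $wv\in A\cup\{rr\}$, and $d(u,w)\le k$. A set of such pairs is a face if their first entries are distinct. For a nonempty nested family $\cN$, let $K(\cN)$ be the subcomplex induced by the pairs with $wv\in A(\cN)$. The first entries that occur in $K(\cN)$ are exactly the vertices of $B_k(Z(\cN))$. So $K(\cN)$ is the join of $|B_k(Z(\cN))|$ nonempty finite sets. By \eqref{eq:hall} and Proposition \ref{prop:count}, this number is at least $|\cN|$. Hence $K(\cN)$ is nonempty and $(|\cN|-2)$-connected.

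We construct a continuous map $f:\Sigma\to K$ with
$$f(\sigma(\cN))\subseteq K(\cN)\qquad\text{for every nonempty nested family }\cN,$$
working through the triangulation of Proposition \ref{prop:triangulation} in order of dimension. If $|\cN|=1$, send the point $\sigma(\cN)$ anywhere in $K(\cN)$. If $|\cN|\ge2$, the boundary of $\sigma(\cN)$ is a sphere of dimension $|\cN|-2$. It has already been mapped into $K(\cN)$, because $K(\cN')\subseteq K(\cN)$ for $\cN'\subseteq\cN$. The map therefore extends over $\sigma(\cN)$ within $K(\cN)$.

Let $g:K\to\Sigma$ send $(u,wv)$ to $\one_{\{v\}}$ and be affine on each face. A point $y\in\Sigma$ lies in the relative interior of some $\sigma(\cN)$, and its support is then $\bigcup\cN$. Every element of $A(\cN)$ has its head in $\bigcup\cN$, so the support of $g(f(y))$ is contained in that of $y$. Thus $g\circ f$ sends every face of $\Sigma$ into itself, and is surjective.

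Choose $y\in\sigma(\cN)$ such that $g(f(y))$ has full support. Then $f(y)$ lies in a face of $K(\cN)$ in which every vertex of $G$ occurs as a head. A face has at most $n$ elements. So every vertex of $G$ occurs in this face exactly once as a head and exactly once as a first entry. For each pair $(u,wv)$ in the face, set $p(v)=w$ and $q(u)=w$. These maps satisfy \eqref{eq:q}.

It remains to show that $p$ is the parent map of an arborescence rooted at $r$. Suppose that $A(\cN)$ contains a dicycle $C$ other than the loop. Among the members of $\cN$ entered by an arc of $C$, take the maximal ones. They are pairwise disjoint, each of them meets $C$, and together they cover $C$. Their union is therefore strong. None of them contains $C$, so there are at least two, which contradicts nestedness. Hence iterating $p$ from any vertex leads to the loop $rr$, as required.
\end{proof}

Adding the arcs $vq(v)$ to $T$ produces an Eulerian multidigraph. One could now shortcut an Euler circuit, as in \cite{aks}, but a shortcut may then span several arcs of length $k$, which costs a constant factor. We instead build a circuit in which each step of the final Hamilton cycle uses only one long arc.

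\begin{theorem}\label{thm:merge}
Let $T$ be a spanning arborescence of $G$ with root $r$ and parent map $p$. If some map $q:V\to V$ satisfies \eqref{eq:q}, then $G^{k+5}$ is Hamiltonian.
\end{theorem}

\begin{proof}
Among the maps satisfying \eqref{eq:q}, choose $q$ to minimize $\sum_v d(v,q(v))$. Let $I=p(V)=q(V)$ be the set of vertices that are not leaves of $T$. Define an auxiliary digraph $D_0$ with nodes $v^-$ and $v^+$ for each $v\in V$, a node $w^*$ for each $w\in I$, and arcs
$$p(v)^*\to v^-,\qquad v^-\to v^+,\qquad v^+\to q(v)^*\qquad(v\in V).$$
By \eqref{eq:q}, $D_0$ is balanced. We call the nodes $w^*$ \emph{junctions} and the arcs $v^-\to v^+$ \emph{marked}. The \emph{length} of an arc from a node labeled $u$ to a node labeled $v$ is $d(u,v)$. Components of auxiliary digraphs are weak components.

To \emph{divert} an arc $a\to b$ through a node $z$ is to replace it by $a\to z$ and $z\to b$. This keeps the digraph balanced, and nodes that were in a common component remain so. We make $D_0$ connected by two rounds of diversions, neither of which affects a marked arc.

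\medskip
\noindent\emph{The first round.} Call $w\in I\setminus\{r\}$ \emph{lonely} if $w^*$ is the only junction in its component of $D_0$. If $w$ is lonely and $v$ is a child of $w$, the dipath $w^*\to v^-\to v^+\to q(v)^*$ shows that $q(v)=w$. By \eqref{eq:q}, $q^{-1}(w)$ is then exactly the set of children of $w$. Choose a child $u_w$ minimizing $d(u_w,w)$, and let $x_w$ be the vertex following $u_w$ on a shortest dipath from $u_w$ to $w$. Then $x_w$ is closer to $w$ than any child of $w$ is, so
\begin{equation}\label{eq:x}
d(x_w,w)=d(u_w,w)-1\le k-1\qquad\text{and}\qquad q(x_w)\ne w.
\end{equation}

For lonely vertices $w$ and $w'$, write $w\rhd w'$ if $x_w=u_{w'}$. This relation has no cycle. Indeed, given a cycle $w_1\rhd\cdots\rhd w_j\rhd w_{j+1}=w_1$, we could redefine $q(u_{w_{i+1}})$ to be $w_i$ for $i=1,\dots,j$. This permutes the values of $q$. By \eqref{eq:x}, it preserves \eqref{eq:q} and lowers $\sum_v d(v,q(v))$ by $j$, contrary to the choice of $q$.

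List the lonely vertices so that $w$ precedes $w'$ whenever $w\rhd w'$. Going through the list, put $w'$ into a set $L$ unless $w\rhd w'$ for some $w$ already in $L$. For each $w\in L$, divert the arc $u_w^+\to w^*$ through $x_w^+$. The resulting digraph $D_1$ has two properties.
\begin{enumerate}
\item[(a)] For each $w\in I\setminus\{r\}$, the component of $w^*$ contains another junction.
\item[(b)] Every walk from a node $v^+$ to the first junction it meets has length at most $k+1$.
\end{enumerate}
For (a), only lonely vertices need to be considered. The diversion for $w\in L$ puts $w^*$ in the component of the different junction $q(x_w)^*$. If $w'$ is lonely and not in $L$, then $w'=q(x_w)$ for some $w\in L$, and the same diversion serves $w'$. For (b), every arc into a junction has length at most $k$, by \eqref{eq:q} and \eqref{eq:x}. The only other arcs leaving nodes of the form $v^+$ are the arcs $u_w^+\to x_w^+$ with $w\in L$. These have length one, and no two of them are consecutive, because no two members of $L$ are related by $\rhd$.

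\medskip
\noindent\emph{The second round.} We first choose disjoint pairs of vertices. Go through the non-root vertices of $T$ in order of increasing depth. If the current vertex is not yet in a pair, is not a leaf, and has no leaf among its children, pair it with one of its children. It is the \emph{upper} vertex of this pair, and the child is the \emph{lower} vertex. All pairs are contained in $I\setminus\{r\}$.

Let $T_0$ be the undirected tree underlying $T[I]$. For a pair $P$, let $E_P$ be the set of edges of $T_0$ with an end in $P$. Obtain a multigraph $\Gamma$ from $T_0$ by adding a new edge $ww'$ whenever $w^*$ and $w'^*$ are distinct junctions in the same component of $D_1$. We claim that there are distinct edges $e_P\in E_P$, one for each pair, whose simultaneous deletion leaves $\Gamma$ connected.

The edge sets whose deletion leaves $\Gamma$ connected are the independent sets of the cographic matroid of $\Gamma$. By Rado's theorem \cite{rado}, a finite family of sets in a matroid has an independent system of distinct representatives if the union of any $m$ of the sets has rank at least $m$, for all $m$. So take $m$ pairs, and let $E$ be the union of their sets $E_P$. Writing $\omega$ for the number of components, the rank of $E$ is
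$$|E|+1-\omega(\Gamma-E)=\omega(T_0-E)-\omega(\Gamma-E).$$
The $2m$ vertices of the pairs are isolated in $T_0-E$, and by (a) none of them is isolated in $\Gamma-E$. A component of $\Gamma-E$ containing $j\ge1$ of these vertices therefore comprises at least $\max\{j,2\}$ components of $T_0-E$. It contributes at least $\max\{j,2\}-1\ge j/2$ to the rank, and every other component contributes at least zero. The rank is thus at least $m$, which proves the claim.

Call a vertex a \emph{stop} if it is the root, a leaf of $T$, or the end of some $e_P$ farther from the root. Let $\rho(v)$ be the length of a shortest dipath in $T$ from $v$ to a stop. Then
\begin{equation}\label{eq:rho}
\rho(v)\le3\qquad\text{for all }v\in V.
\end{equation}
Indeed, $\rho(v)\le1$ if $v$ is the root, a leaf, or the parent of a leaf. If $v$ is the upper vertex of a pair $P$, then the stop given by $e_P$ is $v$, a child of $v$, or a grandchild of $v$, so $\rho(v)\le2$. Every remaining vertex is the lower vertex of a pair. Its children are not lower vertices, so the previous cases apply to them.

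Each vertex $v$ that is not a stop has a child $c(v)$ with $\rho(c(v))=\rho(v)-1$. For every such $v$, divert the arc $v^*\to c(v)^-$ of $D_1$ through $v^-$. Call the resulting digraph $D_2$.

We check that $D_2$ is connected. Let $p(v)v$ be an edge of $T_0$ other than the edges $e_P$. Then $v$ is not a stop, so $D_2$ has the arc $v^*\to v^-$. Since $v^-$ was in the component of $p(v)^*$ in $D_0$, the junctions $v^*$ and $p(v)^*$ are in the same component of $D_2$. The junctions at the ends of a new edge of $\Gamma$ also share a component of $D_2$, as they did in $D_1$. By the claim, all junctions lie in one component. This component contains every node, because $v^-$ and $v^+$ are in the component of $p(v)^*$.

\medskip
\noindent\emph{The Hamilton cycle.} Being balanced and connected, $D_2$ has an Euler circuit. Order $V$ cyclically as the marked arcs appear on this circuit, and suppose that $v$ follows $u$. The part of the circuit from $u^+$ to $v^-$ between their marked arcs uses no marked arc. It first runs to a junction, with length at most $k+1$ by (b), which the second round did not affect. It then takes an arc of length at most one to some node $z^-$. The only unmarked arcs leaving such nodes are the arcs $z^-\to c(z)^-$. Each has length one and lowers $\rho$ by one, so by \eqref{eq:rho} at most three of them follow. Therefore
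$$d(u,v)\le(k+1)+1+3=k+5,$$
and the cyclic order is a Hamilton cycle of $G^{k+5}$.
\end{proof}

This proves Theorem \ref{thm:main}. We now apply it to Eulerian digraphs.

\begin{corollary}\label{cor:euler}
Let $G$ be an $n$-vertex Eulerian digraph with maximum outdegree $\Delta$ and arc-connectivity $\lambda$. Then
$$h(G)\le\lceil\Delta/\lambda\rceil+5\qquad\text{and}\qquad h(G)\le\sqrt{n/2}+7.$$
If $G$ is regular, then $h(G)\le n^{1/3}+7$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}, it suffices to bound $\beta(G)$. Put $k=\beta(G)-1$. We may assume that $k\ge1$, and then some nonempty $Z$ satisfies $|B_k(Z)\setminus Z|<s(Z)$. Let $t$ be the number of source components of $G-Z$ disjoint from $B_k(Z)$, and let $e$ be the total number of arcs leaving these $t$ components. For $1\le i\le k$, let $M_i$ be the set of vertices whose distance to $Z$ is exactly $i$ and which lie in no source component. Put $m=\sum_i|M_i|$. Each of the other $s(Z)-t$ source components has a vertex in $B_k(Z)\setminus Z$, so $m<t$.

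Fix an Euler circuit of $G$. Starting with each of the $e$ arcs, follow the circuit until it first reaches $Z$. Source components can be entered only from $Z$, so each resulting trail avoids them after its first vertex. In particular, no trail contains the first arc of another, and the trails are arc-disjoint. Each starts at distance more than $k$ from $Z$, and this distance drops by at most one per step. So each trail has an arc with tail in $M_i$ for every $i\le k$, and an arc from $M_{i+1}$ to $M_i$ for every $i<k$. Hence $\Delta|M_i|\ge e$ and $|M_i|\,|M_{i+1}|\ge e$. The latter gives $|M_i|+|M_{i+1}|\ge2\sqrt e$, and we obtain
\begin{equation}\label{eq:layers}
t>m\ge ke/\Delta\qquad\text{and}\qquad t>m\ge(k-1)\sqrt e.
\end{equation}

As $e\ge\lambda t$, the first inequality gives $k<\Delta/\lambda$, so $\beta(G)\le\lceil\Delta/\lambda\rceil$. As $e\ge t$, the second gives $t>(k-1)^2$ and $m\ge(k-1)^2$. Then $n\ge t+m>2(k-1)^2$, so $\beta(G)<\sqrt{n/2}+2$.

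Suppose now that $G$ is regular. A set of $j$ vertices, where $1\le j\le\Delta$, is left by at least $j(\Delta-j+1)\ge\Delta$ arcs. So at most $e/\Delta$ of our $t$ components have at most $\Delta$ vertices, and $e/\Delta<t/k$ by \eqref{eq:layers}. Each of the others has more than $\Delta>k$ vertices. Thus
$$n>k\,(t-t/k)=(k-1)\,t\ge(k-1)^3,$$
and $\beta(G)<n^{1/3}+2$.
\end{proof}

The first of our two examples shows that both bounds in terms of $n$ are tight up to their additive constants. The second limits how far the constant in Theorem \ref{thm:main} can be lowered.

\begin{example}\label{ex:layers}
Let $m\ge2$. Take disjoint sets $Q_1,\dots,Q_m$ of size $m$, with all arcs from $Q_i$ to $Q_{i+1}$ for $1\le i<m$. For each $(a,b)\in Q_m\times Q_1$, add a new digraph $H_{ab}$, one arc from $a$ into $H_{ab}$, and one arc from $H_{ab}$ to $b$. For $Z=Q_m$, every $H_{ab}$ contains a source component of $G-Z$, so
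$$|B_{m-1}(Z)|=m^2<m+m^2\le|Z|+s(Z).$$
Hence $h(G)\ge m$ whenever the resulting digraph $G$ is strongly connected.

If each $H_{ab}$ is a single vertex, then $G$ is Eulerian, $n=2m^2$, and $h(G)\ge\sqrt{n/2}$.

Alternatively, obtain $H_{ab}$ from a connected $m$-regular digraph by deleting an arc $xy$, and attach it by the arcs $ay$ and $xb$. Then $G$ is connected and $m$-regular. Circulants provide connected $m$-regular digraphs of every order at least $m+1$, so $G$ can have any order $n\ge m^2(m+2)$. Given $n\ge16$, the largest such $m$ satisfies $n<(m+2)^3$. The maximum exponent of a connected $n$-vertex regular digraph therefore lies between $n^{1/3}-2$ and $n^{1/3}+7$.
\end{example}

\begin{example}\label{ex:claw}
Let $G$ be obtained from a connected undirected graph by replacing each edge with two opposite arcs. Every component of $G-Z$ contains a neighbor of $Z$, so $\beta(G)=1$. Take the graph to be $K_{1,3}$ with each edge subdivided once. In its square, each of the three leaves has only two neighbors, one of which is the center, so the square is not Hamiltonian. Thus $h(G)\ge\beta(G)+2$.
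\end{example}

{\small
\begin{thebibliography}{99}

\bibitem{aharonihaxell}
Ron Aharoni and Penny Haxell.
\newblock Hall's theorem for hypergraphs.
\newblock {\em Journal of Graph Theory}, 35(2):83--88, 2000.

\bibitem{aks}
Hyung-Chan An, Robert Kleinberg, and David~B. Shmoys.
\newblock Approximation algorithms for the bottleneck asymmetric traveling salesman problem.
\newblock arXiv:2012.14233. Preliminary version in {\em APPROX 2010}.

\bibitem{colonurschel}
Enrico~Celestino Col\'on and John Urschel.
\newblock Hamilton powers of {E}ulerian digraphs.
\newblock arXiv:2210.10259, 2022.

\bibitem{dao}
Quang Dao, Christina Meng, Julian Wellman, Zixuan Xu, Calvin Yost-Wolff, and Teresa Yu.
\newblock Extended nestohedra and their face numbers.
\newblock arXiv:1912.00273, 2019.

\bibitem{feichtnersturmfels}
Eva~Maria Feichtner and Bernd Sturmfels.
\newblock Matroid polytopes, nested sets and {B}ergman fans.
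\newblock {\em Portugaliae Mathematica}, 62(4):437--468, 2005.

\bibitem{fleischner}
Herbert Fleischner.
\newblock The square of every two-connected graph is {H}amiltonian.
\newblock {\em Journal of Combinatorial Theory, Series B}, 16(1):29--34, 1974.

\bibitem{kalaimeshulam}
Gil Kalai and Roy Meshulam.
\newblock A topological colorful {H}elly theorem.
\newblock {\em Advances in Mathematics}, 191(2):305--311, 2005.

\bibitem{karaganis}
Jerome~J. Karaganis.
\newblock On the cube of a graph.
\newblock {\em Canadian Mathematical Bulletin}, 11(2):295--296, 1968.

\bibitem{matousek}
Ji\v{r}\'{\i} Matou\v{s}ek.
\newblock {\em Using the {B}orsuk--{U}lam theorem}.
\newblock Universitext. Springer, 2003.

\bibitem{thin}
OpenAI.
\newblock The strong thin tree conjecture.
\newblock Preprint, \url{github.com/openai/math}, September 2026.

\bibitem{postnikov}
Alexander Postnikov.
\newblock Permutohedra, associahedra, and beyond.
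\newblock {\em International Mathematics Research Notices}, 2009(6):1026--1106, 2009.

\bibitem{rado}
Richard Rado.
\newblock A theorem on independence relations.
\newblock {\em Quarterly Journal of Mathematics}, 13:83--89, 1942.

\bibitem{schaarwojda}
G{\"u}nter Schaar and A.~Pawel Wojda.
\newblock An upper bound for the {H}amiltonicity exponent of finite digraphs.
\newblock {\em Discrete Mathematics}, 164(1--3):313--316, 1997.

\bibitem{sekanina}
Milan Sekanina.
\newblock On an ordering of the set of vertices of a connected graph.
\newblock {\em Publications of the Faculty of Science, University of Brno}, 412:137--142, 1960.

\end{thebibliography}
}

\end{document}
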